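\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{question}[dfn]{Question}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\W{{\mathcal W}}
\def\eps{\epsilon}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\del{\delta}
\def\la{\lambda}
\def\si{\sigma}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title{Non-elementary amenable groups in $\Diff(I)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

For a manifold $M$ let $\Diff_c(M)$ be the group of compactly supported $C^\infty$
diffeomorphisms of $M$, regarded as a discrete group. We write $I=(0,1)$, so that
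$\Diff_c(I)$ is contained in the groups of $C^\infty$ diffeomorphisms of $[0,1]$, of the
circle and of the line.

The class $EG$ of {\em elementary amenable} groups is the smallest class which contains the
finite and the abelian groups and is closed under subgroups, quotients, extensions and
directed unions. If one starts instead from the groups whose finitely generated subgroups
have subexponential growth, one gets the larger class $SG$ of {\em subexponentially
amenable} groups. Day \cite{Day} asked whether every amenable group is elementary. For
abstract groups the answer is negative \cite{Grigorchuk}, and there are even amenable groups
outside of $SG$ \cite{BV}. We settle Day's problem for groups of smooth diffeomorphisms of
the interval:

\begin{thm}\label{main}
The group $\Diff_c(I)$ contains a 2-generated amenable subgroup which is not
subexponentially amenable. In particular, this subgroup is not elementary amenable.
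\end{thm}

The same method gives new groups on both sides of this example. Below, $F$ is Thompson's
group, and $EG_\al$ consists of the groups built in $\al$ elementary steps
(see \S\ref{prelim}).

\begin{thm}\label{main2}
For every $0<\eps<1$ there are $a, b\in \Diff_c(I)$ such that the group $G=\<a,b\>$ contains
neither a nonabelian free group nor a copy of $F$, while every finite subset $Y\subset G$
satisfies
\begin{equation}\label{iso}
|aY\setminus Y|+|bY\setminus Y|\ge (1-\eps)|Y|.
\end{equation}
In particular, $G$ is not amenable.
\end{thm}

For comparison, the best constant in (\ref{iso}) for a basis of the free group is $1$.

\begin{thm}\label{main3}
For every countable ordinal $\al$, the group $\Diff_c(I)$ contains a 2-generated elementary
amenable subgroup which does not belong to $EG_\al$.
\end{thm}

In all three theorems the generators can be taken arbitrarily $C^\infty$-close to the
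identity, and every element of the group is infinitely tangent to the identity at each of its
fixed points. At the end of the paper we deduce:

\begin{cor}\label{c:main}
Theorems \ref{main}, \ref{main2} and \ref{main3} hold with $I$ replaced by any smooth
manifold of positive dimension.
\end{cor}

\medskip
Day's problem on the interval was previously solved only in low regularity. Grigorchuk and
Mach\`\i\ \cite{GM} found a group of intermediate growth acting faithfully on $[0,1]$, and
Navas \cite{Navas-growth} realized it by $C^1$ diffeomorphisms. In the same paper Navas showed
that this route stops there: for $\tau>0$, no group of $C^{1+\tau}$ diffeomorphisms of $[0,1]$
has intermediate growth. Amenable groups of $C^2$ diffeomorphisms are studied in
\cite{Navas-amenable} and \cite[\S 4.5]{Navas-book}, where the structure results concern the
class $SG$. To our knowledge, no amenable group outside of $EG$ was known to act faithfully on
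$[0,1]$ with regularity $C^{1+\tau}$ for any $\tau>0$.

The standard candidate was $F$, which is not elementary amenable \cite{CFP} and acts smoothly
by a theorem of Ghys and Sergiescu \cite{GS}. However, $F$ was recently shown to be
nonamenable \cite{OpenAI}; see also \cite{KL}. Since $F$ has no nonabelian free subgroups
\cite{BS}, that result answers the smooth von Neumann problem of \cite[\S 4.2]{BLT}. Theorem
\ref{main2}, whose proof is independent of \cite{OpenAI}, shows that $F$ and the free group
together still do not account for nonamenability in $\Diff_c(I)$. Lastly, Bleak, Brin and
Moore \cite{BBM} constructed elementary amenable subgroups of $F$ whose classes are cofinal in
the ordinal $\varepsilon_0$. Theorem \ref{main3} replaces $\varepsilon_0$ by $\omega_1$; for
abstract groups this is due to Olshanskii and Osin \cite{OO}.

\medskip
{\bf Outline of the proof.} The method comes from Kapovich's embedding of right-angled Artin
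groups in $Ham(S^2)$ \cite{Kapovich}. There, a twist map is lifted to the universal cover,
where it breaks into infinitely many maps with disjoint supports. The relations of the group
only record which supports are disjoint. They therefore survive when the twists are damped, and
the damping makes the action smooth at the points where the supports accumulate. Most
right-angled Artin groups have no faithful $C^2$ action on $[0,1]$, see \cite{BKK2}. We apply
the idea to wreath products, whose relations are of the same kind. Set
$$
W_0=1, \qquad W_{n+1}=W_n\wr \Z,
$$
where the wreath products are restricted. Let $\W$ be the class of groups $G$ such that every
nontrivial element of $G$ survives under a homomorphism to some $W_n$.

\medskip
{\bf Step 1.} Using infinite towers of cyclic covers, we prove:

\begin{thm}\label{step1}
The class $\W$ contains 2-generated groups with the algebraic properties listed in each of
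Theorems \ref{main}, \ref{main2} and \ref{main3}.
\end{thm}

The first and the third constructions use the sparse supports of B.~H.~Neumann and H.~Neumann
\cite{NN}, and the first also uses approximation by solvable groups, as in \cite{Grigorchuk}.
As abstract groups, amenable examples of this type are not new: Reinke \cite{Reinke} obtained
some from exponential maps (see Remark \ref{r:reinke}). The group of Theorem \ref{main2}
appears to be new. We exclude free subgroups by displacing supports, as Brin and Squier do
\cite{BS}. We prove (\ref{iso}) by losing a summable proportion of edges along the tower; a
similar accounting in towers of finite covers is used for torsion groups by Osin \cite{Osin}
and Schlage-Puchta \cite{SP}.

\medskip
{\bf Step 2} (Lifting). We view an open interval as the universal cover of a circle. An action
of a group $K$ on an arc of this circle has infinitely many lifts, with disjoint supports.
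Together with the deck transformation they generate $K\wr\Z$. Smooth actions of the groups
$W_n$ of this form are well known, see \cite{Navas-book}. What we need is that any given finite
subset of $W_n$ can be made to act arbitrarily close to the identity.

\medskip
{\bf Step 3} (Damping). Given $G\in\W$, we let its quotients act on infinitely many disjoint
intervals, as in \cite{FF, BKK1}. By Step 2 these actions can be damped so strongly that their
union is $C^\infty$. This gives the following theorem, which together with Theorem \ref{step1}
implies Theorems \ref{main}, \ref{main2} and \ref{main3}.

\begin{thm}\label{smooth}
Every countable group $G\in \W$ embeds in $\Diff_c(I)$. The embedding can be chosen so that a
given finite subset of $G$ lands in a given $C^\infty$-neighborhood of the identity, and so
that every element is infinitely tangent to the identity at each of its fixed points.
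\end{thm}

\medskip
{\bf Questions.}

\begin{question}
Does $\Diff_c(I)$ contain a finitely presented amenable group which is not elementary
amenable?
\end{question}

\begin{question}
Suppose that a finitely generated amenable group of $C^2$ diffeomorphisms of $[0,1]$ acts
minimally on $(0,1)$. Is it elementary amenable? The actions constructed here are not minimal.
\end{question}

\begin{question}
Does $\W$ contain the fundamental group of a closed hyperbolic 3-manifold?
\end{question}

\section{Wreath products and triangular maps}\label{wreath}

In this section we fix notation and introduce a group $W_\infty\in\W$ which will contain the
groups of Theorems \ref{main} and \ref{main2}.

For a group $K$ we write $K\wr\Z=(\bigoplus_\Z K)\rtimes\<t\>$. The {\em base}
$\bigoplus_\Z K$ consists of the finitely supported functions $u:\Z\to K$. Let $\del_j(x)$ be
the function equal to $x$ at $j$ and to $1$ elsewhere; then
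$t\del_j(x)t^{-1}=\del_{j+1}(x)$. Each element has a unique expression $ut^k$ with $u$ in the
base, and we call $k$ its {\em shift}. Conjugation by an element of shift $k$ translates the
supports of the elements of the base by $k$. We use the convention $[g,h]=ghg^{-1}h^{-1}$.

\begin{lem}\label{closure}
The class $\W$ is closed under subgroups, Cartesian products and the operation
$K\mapsto K\wr\Z$. Every group in $\W$ is residually solvable.
\end{lem}
\proof The groups $W_n$ are solvable, and the claims about subgroups and products are
immediate. Let $K\in\W$ and $1\ne ut^k\in K\wr\Z$. If $k\ne 0$, this element survives in
$\Z=W_1$. Otherwise $u(j)\ne 1$ for some $j$. A homomorphism $K\to W_n$ which does not kill
$u(j)$ induces a homomorphism $K\wr\Z\to W_{n+1}$ which does not kill $u$. \qed

\begin{lem}\label{notfree}
Let $H$ be a nonabelian free group and let $\theta: H\to K\wr\Z$ be a homomorphism. If some
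$\theta(h)$ has nonzero shift, then $\theta$ is not injective.
\end{lem}
\proof Take $1\ne c\in [H,H]$. Then $\theta(c)$ lies in the base, and for large $k$ its support
is disjoint from that of $\theta(h^kch^{-k})$. If $\theta$ were injective, $c$ would commute
with $h^kch^{-k}$. The centralizer of $c$ in $H$ is infinite cyclic and malnormal, so it would
contain $h^k$. Then $c$ and $h$ would have a common nontrivial power. This is impossible, since
$\theta(c)$ has zero shift and $\theta(h)$ does not. \qed

\medskip
{\bf Triangular maps.} Let $\Z^\N$ be the set of integer sequences $x=(x_1,x_2,\ldots)$. A map
$g:\Z^\N\to\Z^\N$ is {\em triangular} if
$$
(gx)_{n+1}=x_{n+1}+c_n(x_1,\ldots,x_n), \qquad n\ge 0,
$$
for some functions $c_n:\Z^n\to\Z$. (The set $\Z^0$ is a point, so $c_0$ is a constant.) These
maps form a group, which acts on each $\Z^n$. For $y\in\Z^n$ the {\em section} $g|_y$ is the
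triangular map defined by
$$
g(y,z)=(gy,\ g|_y\, z), \qquad z\in \Z^\N.
$$
We have $(gh)|_y=g|_{hy}\,h|_y$. Let $W_\infty$ be the set of triangular maps $g$ such that,
for each $n$, the section $g|_y$ is trivial for all but finitely many $y\in\Z^n$. By the last
formula, $W_\infty$ is a group.

Let $t\in W_\infty$ be the map which adds $1$ to the first coordinate. Each $g\in W_\infty$ is
uniquely a product $ut^k$, where $u$ preserves the first coordinate. The map $u$ is determined
by its sections $u|_j$, $j\in\Z$, and these form an arbitrary finitely supported function
$\Z\to W_\infty$. From now on we use the resulting identification
$$
W_\infty=W_\infty\wr\Z.
$$

\begin{lem}\label{winfty}
$W_\infty\in\W$.
\end{lem}
\proof Let $P_n$ be the group of permutations of $\Z^n$ induced by $W_\infty$. The above
description gives $P_0=1$ and $P_{n+1}=P_n\wr\Z$, so $P_n\cong W_n$. A nontrivial triangular
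map acts nontrivially on some $\Z^n$. \qed

\section{Basic facts on amenability}\label{prelim}

{\bf F{\o}lner sets.} By a {\em pair} we mean an ordered pair $(p,q)$ of elements of some
group. A finite nonempty set $Y\subset\<p,q\>$ is {\em $\eta$-F{\o}lner} if
$$
|pY\setminus Y|+|qY\setminus Y|\le\eta|Y|.
$$
By F{\o}lner's criterion, $\<p,q\>$ is amenable if and only if it has an $\eta$-F{\o}lner set
for every $\eta>0$. Two pairs, possibly in different groups, are {\em $R$-close} if they
satisfy the same relations of length at most $R$.

\begin{lem}\label{folner}
Suppose that $\<p,q\>$ is amenable and $\eta>0$. Then there is $R$ such that every pair which
is $R$-close to $(p,q)$ has an $\eta$-F{\o}lner set.
\end{lem}
\proof Represent the elements of an $\eta$-F{\o}lner set for $(p,q)$ by words $w_i$ of length
at most $\ell$. The equalities $w_i=w_j$, $pw_i=w_j$ and $qw_i=w_j$ are relations of length at
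most $R=2\ell+1$. Hence the same words form an $\eta$-F{\o}lner set for any $R$-close pair.
\qed

\medskip
{\bf Subquotients.} A {\em subquotient} of a group is a quotient of one of its subgroups. The
next lemma is a form of the usual argument, going back to Chou \cite{Chou}, for showing that a
group is not elementary.

\begin{lem}\label{notSG}
Let ${\mathcal G}$ be a family of finitely generated groups of exponential growth. Suppose that
every nontrivial normal subgroup of a member of ${\mathcal G}$ has some member of
${\mathcal G}$ as a subquotient. Then no member of ${\mathcal G}$ belongs to $SG$.
\end{lem}
\proof Let ${\mathcal C}$ be the class of groups which have no member of ${\mathcal G}$ as a
subquotient. It suffices to show that $SG\subset{\mathcal C}$. The class ${\mathcal C}$ is
closed under subgroups and quotients. A finitely generated subquotient is a quotient of a
finitely generated subgroup. Therefore ${\mathcal C}$ is closed under directed unions, and it
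contains the groups whose finitely generated subgroups have subexponential growth.

Now let $N\triangleleft G$ with $N, G/N\in{\mathcal C}$, and suppose that a subgroup $H<G$ maps
onto $\Ga\in{\mathcal G}$. The image of $H\cap N$ is normal in $\Ga$. If it is trivial, then
$\Ga$ is a subquotient of $G/N$. Otherwise some member of ${\mathcal G}$ is a subquotient of
$N$. Both cases are excluded, so $G\in{\mathcal C}$. \qed

\medskip
{\bf The elementary hierarchy.} Let $EG_0$ consist of the finite groups and the abelian groups.
A group $G$ is in $EG_{\al+1}$ if it is a directed union of groups in $EG_\al$, or if it has a
normal subgroup $N\in EG_\al$ with $G/N\in EG_0$. For a limit ordinal $\al$ set
$EG_\al=\bigcup_{\be<\al}EG_\be$. These classes increase with $\al$, each is closed under
subgroups and quotients, and their union is $EG$; see \cite{Chou, Osin-classes}.

\section{Proof of Theorem \ref{step1}}

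{\bf The amenable group.} Let $N_0,N_1,\ldots$ be positive integers, to be chosen later. For
$n\ge 0$ define a triangular map $f_n$ as follows. If a sequence begins with
$$
(N_n,N_{n+1},\ldots,N_{n+k-1},0)
$$
for some $k\ge 0$, then $f_n$ adds $1$ to the next coordinate. (Such $k$ is unique.) All other
sequences are fixed. For each $k$, the map $f_n$ has at most two nontrivial sections at points
of $\Z^k$. Hence $f_n\in W_\infty$, and
\begin{equation}\label{recursion}
f_n=\del_0(t)\,\del_{N_n}(f_{n+1}).
\end{equation}
Set $\Ga_n=\<t,f_n\>$. Then $\Ga_n\in\W$ by Lemma \ref{winfty}, and $\Ga_n<\Ga_{n+1}\wr\Z$.

Let $B_n$ be the intersection of $\Ga_n$ with the base, and let $\pi_j:B_n\to\Ga_{n+1}$ be
evaluation at $j$. Each $\pi_j$ is onto, since it sends $t^jf_nt^{-j}$ to $t$ and
$t^{j-N_n}f_nt^{N_n-j}$ to $f_{n+1}$.

\begin{prop}\label{p:notSG}
For any choice of the numbers $N_n$, the group $\Ga_0$ is not in $SG$.
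\end{prop}
\proof We apply Lemma \ref{notSG} to the family $\{\Ga_n\}$. The map $f_{n+1}$ preserves the
first coordinate. Thus $\Ga_n$ acts on $\Z^2$ as the group $\<t,\del_0(t)\>=\Z\wr\Z$, and so it
has exponential growth.

Let $1\ne K\triangleleft\Ga_n$ and let $d\ge 1$ be minimal such that $K$ acts nontrivially on
$\Z^d$. We show by induction on $d$, for all $n$ at once, that some $\Ga_m$ is a subquotient of
$K$.

Suppose that $d=1$. Taking a power, we find $g\in K$ with shift $k>N_n$. The elements $h=f_n$
and $h'=t^{-N_n}f_nt^{N_n}$ have supports $\{0,N_n\}$ and $\{-N_n,0\}$. After translation by
$k$, neither set contains $0$. The commutators $[g,h]$ and $[g,h']$ lie in $K\cap B_n$, and
$$
\pi_0([g,h])=t^{-1}, \qquad \pi_0([g,h'])=f_{n+1}^{-1}.
$$
So $K\cap B_n$ maps onto $\Ga_{n+1}$.

Suppose that $d>1$. Then $K\subset B_n$, and for some $j$ the group $\pi_j(K)$ acts
nontrivially on $\Z^{d-1}$. This group is normal in $\Ga_{n+1}$, because $\pi_j$ is onto. The
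induction hypothesis applies to it. \qed

\medskip
To obtain amenability we compare $\Ga_0$ with solvable groups. For a pair $(p,q)$ in a group
$K$ and for $N\ge 1$, define a pair in $K\wr\Z$ by
$$
\la_N(p,q)=(t,\ \del_0(p)\del_N(q)).
$$
Equation (\ref{recursion}) says that $(t,f_n)=\la_{N_n}(t,f_{n+1})$. Let $L=(t,\del_0(t))$ be
the standard generating pair of $\Z\wr\Z$. Note that $L=\la_N(t,1)$ for every $N$.

\begin{lem}\label{close}
1. If two pairs are $R$-close, then so are their images under $\la_N$.

2. If $p$ has infinite order and $N>R$, then $\la_N(p,q)$ is $R$-close to $L$.
\end{lem}
\proof Write $\la_N(p,q)=(t,f)$. A word $w$ in $t,f$ of length at most $R$ is freely equal to
$$
\Big(\prod_{l=1}^m t^{i_l}f^{e_l}t^{-i_l}\Big)\,t^k,
$$
where $m\le R$, $e_l=\pm1$, and any two of the integers $i_l$ differ by at most $R$. The value
of the bracket at $j$ is a word $w_j(p,q)$. Its $l$-th factor is $p^{e_l}$ if $j=i_l$, is
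$q^{e_l}$ if $j=i_l+N$, and is trivial otherwise. Thus $w_j$ has length at most $R$ and depends
only on $w$, $j$ and $N$. The word $w$ is a relation exactly when $k=0$ and all the $w_j$ are
relations. This proves Part 1.

If $N>R$, then no $w_j$ involves both letters. For $i\in\{i_1,\ldots,i_m\}$ let $\si_i$ be the
sum of the $e_l$ with $i_l=i$. Then $w_i=p^{\si_i}$ and $w_{i+N}=q^{\si_i}$, and the remaining
words $w_j$ are empty. Since $p$ has infinite order, $w$ is a relation exactly when $k=0$ and
all $\si_i$ vanish. The same criterion applies to $L=\la_N(t,1)$. \qed

\begin{prop}\label{p:amenable}
The numbers $N_n$ can be chosen so that $\Ga_0$ is amenable.
\end{prop}
\proof Suppose that $N_0,\ldots,N_{n-1}$ have been chosen, where $n\ge 0$. The pair
$$
L_n=\la_{N_0}\circ\cdots\circ\la_{N_{n-1}}(L)
$$
generates a subgroup of $W_{n+2}$, which is solvable and hence amenable. Let $R_n$ be the
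number which Lemma \ref{folner} provides for $L_n$ and $\eta=1/(n+1)$. Choose any $N_n>R_n$.

Once the whole sequence is chosen, Part 2 of Lemma \ref{close} shows that
$(t,f_n)=\la_{N_n}(t,f_{n+1})$ is $R_n$-close to $L$. By Part 1, the pair $(t,f_0)$ is
$R_n$-close to $L_n$. So $\Ga_0$ has a $\frac{1}{n+1}$-F{\o}lner set for every $n$. \qed

\medskip
By Propositions \ref{p:notSG} and \ref{p:amenable}, the group $\Ga_0$ has the properties
required in Theorem \ref{main}.

\medskip
{\bf The nonamenable group.} Fix $0<\eps<1$ and let $S=\{a,b\}$. We define finite sets
$Q_n\subset\Z^n$, functions $\phi_n:S\times\Z^n\to\Z$ and positive integers $m_n$, starting
from $Q_0=\Z^0$. Given $Q_n$, let the values of $\phi_n$ on $S\times Q_n$ be pairwise distinct
powers of $2$, and let $\phi_n$ vanish elsewhere. Then choose
\begin{equation}\label{m_n}
m_n\ge \frac{2^{n+2}}{\eps}\max\phi_n, \qquad Q_{n+1}=Q_n\times\{0,\ldots,m_n-1\}.
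\end{equation}
We regard each $s\in S$ as the triangular map given by
$$
(sx)_{n+1}=x_{n+1}+\phi_n(s,x_1,\ldots,x_n), \qquad n\ge 0.
$$
For $k\ge n$ the set $Q_k$ projects into $Q_n$. Hence $s|_y=1$ for every
$y\in\Z^n\setminus Q_n$, and $s\in W_\infty$. Set $G=\<a,b\>$. Then $G\in\W$ by Lemma
\ref{winfty}.

Let $X_n$ be the graph with vertex set $\Z^n$ which has an edge $(s,y)$, labelled $s$, from $y$
to $sy$ for each $s\in S$ and $y\in\Z^n$. The projection $X_{n+1}\to X_n$ is an infinite cyclic
cover. Along any lift of the edge $(s,y)$, the last coordinate increases by $\phi_n(s,y)$. We
call the edge $(s,y)$ {\em active} if $y\in Q_n$. Active edges of $X_{n+1}$ project to active
edges of $X_n$.

An edge path is {\em reduced} if it never follows an edge immediately by its reverse. A
{\em circuit} is a reduced closed path of positive length which has no proper closed subpath
of positive length. A circuit crosses each edge at most once. Every reduced closed path of
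positive length has a circuit as a subpath.

\begin{lem}\label{girth}
A circuit in $X_n$ of length at most $n$ contains no active edges.
\end{lem}
\proof For $n=0$ there is nothing to prove. Assume the claim for $n$, and suppose that $\ga$ is
a circuit in $X_{n+1}$ of length at most $n+1$ which contains an active edge. Its projection
$\bar\ga$ to $X_n$ is reduced and closed, and it contains an active edge. Let $\be$ be a subpath
of $\bar\ga$ which is a circuit.

If $\be$ is a proper subpath, then it has length at most $n$, so it has no active edges. Thus
$\phi_n$ vanishes along $\be$, and the corresponding proper subpath of $\ga$ is closed. This is
impossible, since $\ga$ is a circuit.

Hence $\bar\ga$ is itself a circuit, and it crosses each edge at most once. The total change of
the last coordinate along $\ga$ is then a nonempty signed sum of distinct powers of $2$. Such a
sum is nonzero, whereas $\ga$ is closed. \qed

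\begin{prop}\label{p:iso}
Every finite subset $Y\subset G$ satisfies (\ref{iso}).
\end{prop}
\proof We may assume that $Y\ne\emptyset$. Let $E$ be the set of all $(s,g)\in S\times Y$ with
$sg\in Y$. We view $(s,g)$ as an edge from $g$ to $sg$, labelled $s$. We will construct sets
$E=E_0\supset E_1\supset\cdots$ and maps $p_n:Y\to Q_n$ such that
\begin{equation}\label{cut}
p_n(sg)=s\,p_n(g) \hbox{~~for all~~} (s,g)\in E_n, \qquad
|E_n\setminus E_{n+1}|\le \frac{\eps}{2^{n+2}}|E|.
\end{equation}

The map $p_0$ is constant. Suppose that $E_n$ and $p_n$ are given. In each connected component
of the graph $(Y,E_n)$ pick a vertex $g_0$. For $g$ in this component consider the point
$$
gg_0^{-1}\cdot(p_n(g_0),0)\in\Z^{n+1}.
$$
By (\ref{cut}) and connectedness, its first $n$ coordinates form $p_n(g)$. Call its last
coordinate $h(g)$. This defines a function $h:Y\to\Z$ with
\begin{equation}\label{height}
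h(sg)=h(g)+\phi_n(s,p_n(g)) \hbox{~~for all~~} (s,g)\in E_n.
\end{equation}
For $r\in\{0,\ldots,m_n-1\}$, say that $r$ {\em cuts} the edge $(s,g)\in E_n$ if
$$
\left\lfloor\frac{h(sg)+r}{m_n}\right\rfloor\ne\left\lfloor\frac{h(g)+r}{m_n}\right\rfloor.
$$
By (\ref{height}), each edge is cut by at most $\max\phi_n$ values of $r$. Averaging over $r$
and using (\ref{m_n}), we find a value $r$ which cuts at most $\eps 2^{-n-2}|E|$ edges. Remove
these edges from $E_n$ to get $E_{n+1}$, and set
$$
p_{n+1}(g)=\big(p_n(g),\ (h(g)+r) \bmod m_n\big)\in Q_{n+1}.
$$
Along an edge $(s,g)\in E_{n+1}$ the last coordinate of $p_{n+1}$ increases by exactly
$\phi_n(s,p_n(g))$. Thus $p_{n+1}(sg)=s\,p_{n+1}(g)$, which completes the construction.

Now take $n=|Y|$. By (\ref{cut}), $p_n$ extends to a label-preserving map from the graph
$(Y,E_n)$ to $X_n$ which sends every edge to an active edge. In both graphs a path is reduced
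exactly when its label is a reduced word. A circuit in $(Y,E_n)$ would have length at most $n$.
Its image would be a reduced closed path, and so it would contain a circuit of length at most
$n$ made of active edges. Lemma \ref{girth} excludes this.

Therefore $(Y,E_n)$ is a forest, and $|E_n|\le|Y|$. On the other hand, (\ref{cut}) gives
$|E_n|\ge(1-\eps/2)|E|$. Hence $|E|\le(1+\eps)|Y|$, and
$$
|aY\setminus Y|+|bY\setminus Y|=2|Y|-|E|\ge(1-\eps)|Y|,
$$
as required. \qed

\begin{lem}\label{section}
If $g\in G$ has word length at most $n$ and fixes $y\in\Z^n$, then $g|_y=1$.
\end{lem}
\proof A word for $g$ traces a closed path of length at most $n$ in $X_n$, based at $y$. It
suffices to show that, for $k\ge n$, every lift to $X_k$ of a closed path $\ga$ of length at
most $n$ is closed.

We use induction on the length of $\ga$. If this length is positive, then $\ga$ has a closed
subpath $\be$ which is either an edge followed by its reverse, or a circuit. In the first case
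all lifts of $\be$ are closed. In the second case $\be$ has no active edges, by Lemma
\ref{girth}. Then no edge lying over $\be$ is active, so the coordinates $x_{n+1},\ldots,x_k$
are constant along each lift of $\be$. Again all lifts are closed. Now delete $\be$ from $\ga$
and apply the induction hypothesis. \qed

\begin{prop}\label{p:nofree}
The group $G$ contains neither a nonabelian free group nor a copy of $F$.
\end{prop}
\proof The commutator subgroup of $F$ is nonabelian and simple \cite{CFP}, while $G$ is
residually solvable. So $G$ does not contain $F$.

Suppose that $u,v\in G$ form a basis of a free subgroup $H$ of rank two. Choose $n$ so that $u$
and $v$ have word length at most $n$. If $H$ fixes a point $y\in\Z^k$, then
$\theta_y(h)=h|_y$ defines a homomorphism
$$
\theta_y:H\to W_\infty=W_\infty\wr\Z.
$$
Let $P$ be the set of points $y\in\Z^k$, $0\le k<n$, such that $H$ fixes $y$ and $\theta_y(H)$
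contains an element of nonzero shift. For $y\in P$ one of the sections $u|_y, v|_y$ is
nontrivial, so $P$ is finite. By Lemma \ref{notfree}, each $\theta_y$ with $y\in P$ has
nontrivial kernel. In a nonabelian free group, finitely many nontrivial normal subgroups have
nontrivial intersection. Thus there is $w\in H\setminus\{1\}$ with $w|_y=1$ for all $y\in P$.

We claim that $w$ fixes every $x\in\Z^\N$. If $H$ fixes $(x_1,\ldots,x_n)$, then $u$ and $v$
fix $x$ by Lemma \ref{section}, and so does $w$. Otherwise let $k<n$ be maximal such that $H$
fixes $y=(x_1,\ldots,x_k)$. Some element of $H$ moves $(y,x_{k+1})$, which means that $y\in P$.
Then $w$ fixes $y$ and $w|_y=1$, so $wx=x$. Hence $w=1$, a contradiction. \qed

\medskip
By Propositions \ref{p:iso} and \ref{p:nofree}, the group $G$ has the properties required in
Theorem \ref{main2}.

\medskip
{\bf Elementary groups of large class.}

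\begin{prop}
For every countable ordinal $\al$ there is a finitely generated group in $\W\cap EG$ which is
not in $EG_\al$. It can be taken to be 2-generated.
\end{prop}
\proof We prove the first statement by induction. For $\al=0$ take $\Z\wr\Z$.

Suppose that $K$ works for $\al$. The group $K\wr\Z$ is finitely generated and lies in
$\W\cap EG$. We claim that it is not in $EG_{\al+1}$. It contains $K$, so it is not in $EG_\al$.
Being finitely generated, it is not a directed union of groups in $EG_\al$ either. Let $N$ be a
normal subgroup with finite or abelian quotient. Then some power $t^k$, $k\ge1$, is central
modulo $N$. So $N$ contains
$$
[t^k,\del_0(x)]=\del_k(x)\del_0(x^{-1})
$$
for every $x\in K$. Evaluating at $k$, we see that $K$ is a subquotient of $N$. Therefore
$N\notin EG_\al$, and the claim follows.

Now let $\al$ be a limit ordinal, the supremum of $\al_1<\al_2<\cdots$. Let $K_i$ work for
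$\al_i$, and let $x_{i,1},\ldots,x_{i,d_i}$ generate $K_i$. Set
$$
u_i=\prod_{l=1}^{d_i}\del_{il}(x_{i,l})\in K_i\wr\Z.
$$
The support of $u_i$ lies in $i\Z$. Let $H$ be the subgroup of $\prod_i(K_i\wr\Z)$ generated by
$$
\bar t=(t,t,\ldots), \qquad \bar u=(u_1,u_2,\ldots).
$$
Then $H\in\W$ by Lemma \ref{closure}. Let $B\triangleleft H$ be the subgroup generated by the
elements $\bar t^{\,k}\bar u\,\bar t^{\,-k}$, $k\in\Z$. Evaluation of the $i$-th component at
$0$ maps $B$ onto $K_i$. Hence $H$ lies in no $EG_{\al_i}$, that is, $H\notin EG_\al$.

If $0<|k-k'|<i$, then $t^ku_it^{-k}$ and $t^{k'}u_it^{-k'}$ have disjoint supports and commute.
So the commutator of any two generators of $B$ lies in $D=\bigoplus_i(K_i\wr\Z)$. This subgroup
is normal in the product, and therefore $[B,B]\subset D$. The group $D$ is elementary amenable
and $H/[B,B]$ is metabelian. Thus $H\in EG$.

The groups obtained at limit ordinals are 2-generated. Replacing $\al$ by $\al+\omega$ gives
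the second statement. \qed

\medskip
Theorem \ref{step1} is now proved. \qed

\section{Lifting to the interval}\label{lifting}

For a bounded open interval $J$ we extend the elements of $\Diff_c(J)$ by the identity to $\R$.
We measure their distance from the identity by
$$
\|f\|_r=\max_{0\le k\le r}\ \sup_{\R}|D^k(f-id)|.
$$
Composition of diffeomorphisms supported in $\bar J$ is continuous in the $C^r$ topology.

We call an action $\rho:K\to\Diff_c(J)$ {\em nested} if the following hold for all $g,h\in K$:

\smallskip
(N1) The function $\rho(g)-id$ vanishes to infinite order at every fixed point of $\rho(g)$.

(N2) If $V$ is a component of the set of points moved by $\rho(g)$, then $\rho(h)(V)$ is either
equal to $V$ or disjoint from $V$.

\begin{dfn}
A countable group $K$ is {\em soft} if for every bounded open interval $J$, every finite set
$T\subset K$, every $r\ge1$ and every $\eps>0$, there is a faithful nested action
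$\rho:K\to\Diff_c(J)$ with $\|\rho(g)\|_r<\eps$ for all $g\in T$.
\end{dfn}

\begin{prop}\label{lift}
If $K$ is soft, then so is $K\wr\Z$.
\end{prop}
\proof Let $J$, $T\subset K\wr\Z$, $r$ and $\eps$ be given. Choose a smooth vector field on
$\R$ which is positive on an open interval $U$ with $\bar U\subset J$ and vanishes elsewhere.
Let $\tau$ be its time-$s$ map, where $s>0$ is so small that
\begin{equation}\label{slow}
\|\tau^k\|_r<\eps \hbox{~~whenever $k$ is the shift of an element of $T$.}
\end{equation}
Pick $p\in U$. The intervals $U_j=[\tau^j(p),\tau^{j+1}(p))$, $j\in\Z$, partition $U$. Thus $U$
is the universal cover of the circle $U/\<\tau\>$, and $J'=(p,\tau(p))$ is a lift of an arc of
this circle.

Let $\rho':K\to\Diff_c(J')$ be any faithful nested action. The actions
$$
\rho'_j(x)=\tau^j\rho'(x)\tau^{-j}, \qquad j\in\Z,
$$
are supported in the disjoint intervals $\tau^j(J')$. Hence they commute with each other, and
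conjugation by $\tau$ takes $\rho'_j$ to $\rho'_{j+1}$. We obtain a homomorphism
\begin{equation}\label{induced}
\rho:K\wr\Z\to\Diff_c(J), \qquad \rho(ut^k)=\Big(\prod_{j}\rho'_j(u(j))\Big)\circ\tau^k,
\end{equation}
where only finitely many factors are nontrivial.

We check that $\rho$ is faithful and nested. Let $g=ut^k$. If $k\ne0$, then $\rho(g)$ maps each
$U_j$ onto $U_{j+k}$, so the set of points which it moves is exactly $U$. This interval is
invariant under the whole group, which gives (N2). Condition (N1) holds because $\rho(g)$ is
smooth and equals the identity on the two closed rays forming $\R\setminus U$.

If $k=0$, then $\rho(g)$ agrees with $\rho'_j(u(j))$ on $\tau^j(J')$, and it is the identity
near every point outside of these intervals. So $\rho(g)\ne id$ unless $u=1$, and (N1) follows
from the same property of $\rho'$. A component $V$ as in (N2) lies in some $\tau^j(J')$. An
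element of nonzero shift moves this interval off itself, and an element of zero shift acts on
it through $\rho'_j$. Hence (N2) also follows from the same property of $\rho'$.

It remains to choose $\rho'$. The map $\tau$ and the interval $J'$ are already fixed. Let
$T'\subset K$ be the finite set of all values $u(j)$ with $ut^k\in T$. Since $K$ is soft, we can
make $\|\rho'(x)\|_r$ as small as we wish for all $x\in T'$. By (\ref{induced}) and continuity
of composition, $\rho(ut^k)$ is then as $C^r$-close to $\tau^k$ as we wish, for all $ut^k\in T$.
In view of (\ref{slow}), we can achieve $\|\rho(g)\|_r<\eps$ for all $g\in T$. \qed

\medskip
Since the trivial group is soft, we get:

\begin{cor}\label{Wn}
Every group $W_n$ is soft.
\end{cor}

\begin{rem}
In \cite{Kapovich} the damping keeps the supports in place, and the action stays faithful for
all but countably many values of a parameter. Here, slowing down $\tau$ shrinks $J'$, so the
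levels have to be damped one at a time, from the outside in. In exchange, every choice gives a
faithful action.
\end{rem}

\section{Damping}\label{damping}

{\bf Infinitely many quotients.} Theorem \ref{smooth} is the case $J=I$ of the following
statement.

\begin{prop}\label{soft}
Every countable group $G\in\W$ is soft.
\end{prop}
\proof Let $J$, $T\subset G$, $r$ and $\eps$ be given. We may assume that $G\ne1$. List the
nontrivial elements of $G$ as $g_1,g_2,\ldots$, and choose homomorphisms
$\psi_i:G\to W_{n_i}$ with $\psi_i(g_i)\ne1$. Let $J_1,J_2,\ldots$ be pairwise disjoint open
intervals, all contained in one compact subinterval of $J$.

Composing $\psi_i$ with an action provided by Corollary \ref{Wn}, we get a nested action
$\rho_i:G\to\Diff_c(J_i)$ such that $\rho_i(g_i)\ne id$ and
\begin{equation}\label{decay}
\|\rho_i(g)\|_{r+i}<2^{-i}\eps \hbox{~~for all~~} g\in T\cup\{g_1,\ldots,g_i\}.
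\end{equation}
Let $\rho(g)$ be the bijection of $\R$ which equals $\rho_i(g)$ on each $J_i$ and is the
identity elsewhere. This defines an action of $G$, and it is faithful because $\rho(g_i)$ moves
a point of $J_i$. We have
\begin{equation}\label{series}
\rho(g)-id=\sum_{i=1}^\infty(\rho_i(g)-id).
\end{equation}

For a fixed $g$, the estimate (\ref{decay}) holds for all large $i$. So the series
(\ref{series}) converges uniformly together with its derivatives of every order. Thus $\rho(g)$
is smooth, and so is its inverse $\rho(g^{-1})$. It follows that $\rho(g)\in\Diff_c(J)$. For
$g\in T$, summing (\ref{decay}) gives $\|\rho(g)\|_r<\eps$.

A fixed point of $\rho(g)$ is fixed by every $\rho_i(g)$. Differentiating (\ref{series}) term by
term therefore gives (N1). Each component of the set of points moved by $\rho(g)$ lies in a
single $J_i$, where $\rho$ agrees with $\rho_i$. This gives (N2). \qed

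\medskip
Applying Theorem \ref{smooth} to the groups of Theorem \ref{step1}, we obtain Theorems
\ref{main}, \ref{main2} and \ref{main3}. \qed

\begin{rem}
The groups of Theorems \ref{main} and \ref{main2} also act faithfully and smoothly on a closed
interval with no global fixed point in the interior. Indeed, each of them lies in $K\wr\Z$ for
a countable subgroup $K<W_\infty$ and contains an element of nonzero shift. The group $K$ is
soft by Proposition \ref{soft}. Now restrict the action (\ref{induced}) to $\bar U$.
\end{rem}

\begin{rem}\label{r:reinke}
Reinke \cite{Reinke} proved that the iterated monodromy groups of post-singularly finite
exponential maps are amenable and not subexponentially amenable. These groups are generated by
triangular maps with a bounded number of nontrivial sections on each level, so they lie in
$W_\infty$. By Theorem \ref{smooth}, they too embed in $\Diff_c(I)$.
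\end{rem}

\medskip
{\bf Other manifolds.}

{\em Proof of Corollary \ref{c:main}.} A manifold $M$ of dimension $n\ge1$ contains an open
subset diffeomorphic to $I\times S^{n-1}$. For $f\in\Diff_c(I)$, the map $f\times id$ is
compactly supported in this subset, and so it extends by the identity to $M$. This embeds
$\Diff_c(I)$ in $\Diff_c(M)$. \qed

\end{document}
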